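\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\pt}{\pi_1^{\mathrm{top}}}
\newcommand{\pe}{\pi_1^{\text{\'et}}}
\newcommand{\pl}{\pi_1^{\ell}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Gal}{\operatorname{Gal}}
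\newcommand{\Hom}{\operatorname{Hom}}

\title{Anabelian Neighborhoods over $\overline{\mathbb{Q}}$:\\ Reconstruction from Finitely Presented Groups and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Statement of Results}

Grothendieck predicted in his letter to Faltings \cite{Gro} that every point of a smooth variety over a finitely generated field of characteristic zero has arbitrarily small anabelian Zariski neighborhoods. Schmidt and Stix proved this \cite{SS}; see also Hoshi \cite{Hos}. Their theorem concerns arithmetic fundamental groups, and it depends on the action of the Galois group of the base field.

Bogomolov \cite{Bog} proposed that function fields of dimension $\geq 2$ are anabelian with no such action. The resulting conjecture of Bogomolov--Pop was proved over $\overline{\mathbb F}_p$ by Bogomolov--Tschinkel \cite{BT} and Pop \cite{Pop}. Over $\Qb$ it was proved by Pop in dimension $\geq 3$ and by Silberstein for surfaces; see \cite[\S1]{Sil}. A recent preprint \cite{OAI} treats all algebraically closed fields. The input to these theorems is the inverse limit of the fundamental groups of \emph{all} open subsets of a variety, which is not finitely generated. The description of $G_\Q$ by Pop and Topaz \cite{PT} likewise uses infinitely many line arrangements at once.

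We show that one well-chosen open subset is enough. Every smooth variety of dimension $\geq2$ over $\Qb$ has a basis of open subsets, each of which can be recovered from its own finitely presented geometric fundamental group.

Fix $\Qb\subset\C$ and a prime $\ell$. A \textbf{variety} is a smooth, quasi-projective, geometrically connected scheme over a subfield of $\C$. We write $\pt(V)$ and $H^i(V,-)$ for the fundamental group and cohomology of $V(\C)$. The profinite completion $\pe(V)$ of $\pt(V)$ is the \emph{geometric} \'etale fundamental group, and $\pl(V)$ is its maximal pro-$\ell$ quotient. A unit $u$ on $V_\C$ has a \textbf{Kummer class} $[u]\in H^1(V,\Z)$, represented by $\dlog u/2\pi i$. These classes span a subspace $\cK(V)\subseteq H^1(V,\Ql)$. A nonconstant unit $u$ is \textbf{exceptional} if $1-u$ is also a unit.

\begin{definition}
A continuous homomorphism $\alpha:\pl(V)\to\pl(U)$ is \textbf{nondegenerate} if $\alpha^*:H^1(U,\Ql)\to H^1(V,\Ql)$ is injective on $\cK(U)$ and, for $a_i,b_i\in\cK(U)$, the relation $\sum\alpha^*a_i\cup\alpha^*b_i=0$ in $H^2(V,\Ql)$ implies $\sum a_i\cup b_i=0$ in $H^2(U,\Ql)$.
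\end{definition}

Every isomorphism is nondegenerate, as is every homomorphism induced by a dominant morphism (Lemma~\ref{nondeg}).

\begin{definition}
Let $U$ be an affine variety over a number field $k$, and let $K|k$ be a finite Galois extension. We call $U$ \textbf{anabelian}, with \textbf{splitting field} $K$, if the following hold.
\begin{enumerate}
\item[(A1)] The $\Q$-algebra $\cO(U_K)$ is generated by exceptional units, and the Kummer classes of its units span $\cK(U)$.
\item[(A2)] For every complex variety $V$ and every nondegenerate $\alpha:\pl(V)\to\pl(U)$, there is a unique pair $(f,c)$, consisting of a morphism of schemes $f:V\to U_K$ and a scalar $c\in\Ql^\times$, such that
\[
\alpha^*[u]=c\,[f^*u]\qquad\text{for all }u\in\cO(U_K)^\times .
\]
\end{enumerate}
\end{definition}

Such an $f$ amounts to an embedding $\sigma:K\to\C$ together with a morphism of complex varieties $V\to U_\sigma=U_K\otimes_\sigma\C$. Condition (A2) is tested against all varieties $V$, and $\alpha$ is not assumed to respect inertia groups or any Galois action.

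\begin{theorem}[The Anabelian Neighborhood Theorem]\label{main}
Let $W$ be a variety of dimension $\geq2$ over a number field $k$, let $B\subset W$ be a finite set of closed points, and let $K_0$ be a number field. There is an anabelian open subset $U\subseteq W$ which contains $B$ and whose splitting field contains $K_0$.
\end{theorem}

\begin{corollary}\label{isom}
Let $U$ and $U'$ be anabelian, with splitting fields $K$ and $K'$. For every isomorphism $\alpha:\pl(U')\to\pl(U)$, the morphism $f$ of (A2) descends to an isomorphism of schemes $U'_{K'}\to U_K$. Hence $\pe(U)\simeq\pe(U')$ if and only if $U_{\Qb}$ and $U'_{\Qb}$ are isomorphic as schemes.
\end{corollary}

The birational theorems do not apply here, because an isomorphism between two of these groups is not known to lift to the Galois groups of the function fields. Our proof has two parts.
\begin{enumerate}
\item The \emph{local theory} uses Hodge theory to extract functions on $V$ from $\alpha$. It shows that $\alpha$ respects any sum that can be formed in two independent ways.
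\item The \emph{global theory} encodes the whole coordinate ring of $U$ in finitely many such sums, including the divisors removed in order to do the encoding.
\end{enumerate}

Condition (A2) compares $\alpha$ with $f$ on Kummer classes. The comparison can be extended to any prescribed finite quotient.

\begin{theorem}[The Approximation Theorem]\label{approx}
In Theorem~\ref{main}, let $\psi:\pe(W)\to\Gamma$ be a surjection onto a finite group. Then $U$ can be chosen with the following further property. Let $V$ be a complex variety, let $\alpha:\pe(V)\to\pe(U)$ be an isomorphism, and let $\tilde f:V\to U_{\Qb}$ lift the morphism $f$ of (A2). Then $\psi\circ\alpha$ and $\psi\circ\tilde f_*$ are conjugate under $\Gamma$.
\end{theorem}

Silberstein deduced from his theorem that $G_k=\Out(G_{\Qb(X)})$ when $\Aut(\Qb(X))=G_k$. He asked whether $G_k$ is also the outer automorphism group of a finitely presented profinite group coming from geometry \cite[\S1]{Sil}. We obtain this at every finite level.

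\begin{corollary}\label{galois}
In Theorem~\ref{approx}, suppose that $G_k\to\Aut(\Qb(W))$ is bijective. Then the restriction map $G_k\to\Gal(K|k)$ factors canonically through $\Out(\pe(U))$. Moreover, for every automorphism $\alpha$ of $\pe(U)$ there is $g\in G_k$ such that $\psi\circ\alpha$ and $\psi\circ g_*$ are conjugate.
\end{corollary}

We do not prove that $\Out(\pe(U))=G_k$ for a single $U$, so Silberstein's question remains open in its exact form.

For the discrete fundamental group the Galois ambiguity disappears. Call a complex variety $Y$ \textbf{strongly rigid} if every complex variety of the same dimension which is homotopy equivalent to $Y$ is isomorphic to $Y$ or to its complex conjugate. Rigidity theorems of this kind are known for special classes, such as compact quotients of irreducible bounded symmetric domains of dimension $\geq2$ \cite{Siu} and certain quotients of products of curves \cite{Cat}. Over $\Qb$, strong rigidity holds locally on every variety of dimension $\geq2$.

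\begin{theorem}[The Local Strong Rigidity Theorem]\label{rigid}
In Theorem~\ref{main}, $U$ can be chosen so that the following hold.
\begin{enumerate}
\item For every complex variety $V$ and every isomorphism $\alpha:\pt(V)\to\pt(U)$, the embedding $\sigma$ attached to $\alpha$ restricts on $k$ to the inclusion or to its complex conjugate. Thus $f$ is a holomorphic or antiholomorphic map $V(\C)\to U(\C)$.
\item For $\tau\in G_\Q$, we have $\pt(U^\tau)\simeq\pt(U)$ if and only if $U^\tau_\C$ is isomorphic to $U_\C$ or to its complex conjugate.
\item $U_\C$ is strongly rigid.
\end{enumerate}
\end{theorem}

Part 2 shows that the phenomenon found by Serre \cite{Ser}, of conjugate varieties with different fundamental groups, occurs in every birational class of dimension $\geq 2$ that does not rule it out by symmetry. Part 3 characterizes the field $\Qb$.

\begin{corollary}[A Belyi Theorem in Higher Dimension]\label{belyi}
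A function field of dimension $\geq2$ over $\C$ is defined over $\Qb$ if and only if it has a strongly rigid model.
\end{corollary}

Earlier higher-dimensional forms of Belyi's theorem use branch divisors which are rigid under deformation \cite{Par}, or Lefschetz pencils \cite{GD,Jav}.

\section{The Geometric Interpretation of Free Quotients}

In this section and the next, all varieties are complex, and we fix an embedding $\Ql\subset\C$.

We use the following facts from Deligne \cite{Del}. Let $\overline V$ be a smooth compactification of $V$ with normal crossing boundary. Global logarithmic $p$-forms on $\overline V$ are closed and inject into $H^p(V,\C)$. Every $a\in H^1(V,\C)$ can be written uniquely as
\[
a=\theta(a)+\overline{\theta'(a)},
\]
where $\theta(a)$ is a logarithmic $1$-form and $\theta'(a)$ is a holomorphic $1$-form on $\overline V$. The maps $\theta$ and $\theta'$ are additive and commute with pullback. For a unit $u$ we have $\theta[u]=\dlog u/2\pi i$ and $\theta'[u]=0$. In particular, $\cO(V)^\times/\C^\times$ injects into $H^1(V,\Z)$.

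\begin{lemma}\label{nondeg}
Every isomorphism $\pl(V)\to\pl(U)$ is nondegenerate. A nondegenerate homomorphism to $\pl(U)$ remains nondegenerate after composition with the map induced by a dominant morphism $U\to U_1$.
\end{lemma}

\begin{proof}
An extension of $\pl(V)$ by $\Z/\ell^r$ splits as soon as its pullback to $\pt(V)$ splits. Hence $H^2(\pl(V),\Z/\ell^r)\to H^2(V,\Z/\ell^r)$ is injective for all $r$. The linear relations among cup products of classes of degree one therefore depend only on $\pl(V)$, which gives the first claim. For the second, Kummer classes and their products are represented by logarithmic forms, and pullback of forms by a dominant morphism is injective.
\end{proof}

\begin{lemma}[The Uniqueness Lemma]\label{unique}
Let $u,v$ be exceptional units on $V$, and let $c,d\in\C^\times$. If $c[u]=d[v]$ and $c[1-u]=d[1-v]$, then $u=v$ and $c=d$.
\end{lemma}

\begin{proof}
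Apply $\theta$ and divide the second equation by the first. This gives $u/(u-1)=v/(v-1)$.
\end{proof}

A \textbf{pencil} on $V$ is a surjective morphism $h:V\to C$ onto a smooth curve, with connected general fiber. It is surjective on fundamental groups. It is determined by its field $N=h^*\C(C)$, which is algebraically closed in $M=\C(V)$. Let $\Omega_N$ be the image of $\Omega^1_{N/\C}$ in $\Omega^1_{M/\C}$; it has dimension one over $N$. We will use three elementary facts.
\begin{itemize}
\item If $a\in h^*H^1(C,\C)$, then $\theta(a)$ and $\theta'(a)$ lie in $\Omega_N$.
\item If $u\in M^\times$ and $\dlog u\in\Omega_N$, then $u\in N$.
\item For distinct pencils, $N_1\cap N_2=\C$, and nonzero elements of $\Omega_{N_1}$ and $\Omega_{N_2}$ are linearly independent over $M$.
\end{itemize}

\begin{theorem}[Arapura \cite{Ara}; see also \cite{ACM}]
Let $\Sigma(V)$ be the closed set of characters $\chi\in\Hom(\pt(V),\C^\times)$ with $H^1(V,\chi)\neq0$. Every positive-dimensional irreducible component of $\Sigma(V)$ through the trivial character has the form $h^*\Hom(\pt(C),\C^\times)$ for a pencil $h:V\to C$.
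\end{theorem}

\begin{proposition}\label{pencil}
Let $\alpha:\pl(V)\to\pl(U)$ be continuous, and let $g:U\to C_0$ be a morphism to an affine curve. Suppose that $E=\alpha^*g^*H^1(C_0,\Ql)$ has dimension $\geq2$. Then $E\subseteq h^*H^1(C,\Ql)$ for some pencil $h:V\to C$.
\end{proposition}

\begin{proof}
The image $\Phi$ of $\pl(V)$ in the free pro-$\ell$ group $\pl(C_0)$ is a free pro-$\ell$ group. Its rank is at least $2$, because $E\subseteq\Hom(\Phi,\Ql)$. For $a\in E$ close to $0$, the character $\chi=\exp(a)$ of $\Phi$ is defined. Continuous cocycles $\Phi\to\Ql(\chi)$ can be prescribed freely on a basis of $\Phi$, whereas the coboundaries form a space of dimension at most one. Since $\pt(V)$ has dense image in $\Phi$, we get $\chi\in\Sigma(V)$.

The set $\Sigma(V)$ is defined over $\Q$, and so is the union of those components which miss the trivial character. That union therefore misses an $\ell$-adic neighborhood of the trivial character. So for small $a\neq0$, the character $\exp(a)$ comes from one of the finitely many pencils $h_i:V\to C_i$ in Arapura's theorem. Then $a$ vanishes on $\ker h_{i*}$, and $a\in h_i^*H^1(C_i,\Ql)$. After scaling, we see that $E$ is covered by finitely many of these subspaces, so it lies in one of them.
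\end{proof}

\begin{corollary}\label{fields}
Let $\alpha:\pl(V)\to\pl(U)$ be nondegenerate. For every exceptional unit $u$ on $U$ there is a unique pencil on $V$, with field $N_u$, from which both $\alpha^*[u]$ and $\alpha^*[1-u]$ are pulled back. If $u$ and $v$ are algebraically independent exceptional units, then $N_u\neq N_v$.
\end{corollary}

\begin{proof}
For existence, apply Proposition~\ref{pencil} to $u:U\to\mathbb P^1\setminus\{0,1,\infty\}$. Uniqueness holds because a nonzero class has $\theta\neq0$ or $\theta'\neq0$.

The forms $\dlog u\wedge\dlog v$ and $\dlog u\wedge\dlog(1-v)$ are linearly independent over $\C$. By nondegeneracy, so are $\alpha^*[u]\cup\alpha^*[v]$ and $\alpha^*[u]\cup\alpha^*[1-v]$. They cannot both come from $H^2$ of one curve.
\end{proof}

\section{The Local Theory: Pentagons and Sums}

Fix a nondegenerate $\alpha:\pl(V)\to\pl(U)$, and put $M=\C(V)$.

\begin{definition}
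A \textbf{pentagon} on $U$ is a pair $(x,y)$ of algebraically independent functions such that $x$, $y$, $x-1$, $y-1$ and $x-y$ are units. Equivalently, it is a dominant morphism $U\to\cM_{0,5}$.
\end{definition}

\begin{proposition}[The Pentagon Lemma]\label{pentagon}
For every pentagon $(x,y)$ on $U$ there are a pentagon $(x',y')$ on $V$ and a scalar $c\in\Ql^\times$ such that $\alpha^*$ sends the classes of $x,y,x-1,y-1,x-y$ to $c$ times the classes of $x',y',x'-1,y'-1,x'-y'$, respectively.
\end{proposition}

\begin{proof}
For $t\in\C$, define a homomorphism from $\cO(U)^\times$ to the logarithmic $1$-forms on $V$ by
\[
\delta(u)=\theta(\alpha^*[u])+t\,\theta'(\alpha^*[u]).
\]
If $u$ is exceptional, then $\delta(u)$ and $\delta(1-u)$ lie in $\Omega_{N_u}$. Consider the six points
\[
0,\quad P=\delta(x),\quad Q=\delta(y),\quad P'=\delta(x-1),\quad Q'=\delta(y-1),\quad R=\delta(x-y)
\]
of the $M$-vector space $\Omega^1_{M/\C}$. The five Kummer classes are linearly independent, and so are their images under $\alpha^*$. Hence either the five values of $\theta$, or the five values of $\theta'$, span a complex vector space of dimension $\geq3$. It follows that, for all but finitely many $t$, the six points are distinct and their $\C$-span has dimension $\geq3$. Fix such a $t$.

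The fields $N_x$, $N_y$ and $N_{x/y}$ are distinct by Corollary~\ref{fields}. In particular, $P$ and $Q$ are linearly independent over $M$. The exceptional units $x$, $y$ and $x/y$ show that there are $x'\in N_x$, $y'\in N_y$ and $r\in N_{x/y}$, all different from $0$ and $1$, with
\begin{equation}\label{three}
P'=\frac{x'}{x'-1}P,\qquad Q'=\frac{y'}{y'-1}Q,\qquad R-Q=\frac{r}{r-1}(P-Q).
\end{equation}
Thus $R=(rP-Q)/(r-1)$. The exceptional unit $(x-y)/(x-1)$ shows that $R$ lies on the affine line through $P'$ and $Q'$. This says that
\[
r\Bigl(1-\frac1{x'}\Bigr)-\Bigl(1-\frac1{y'}\Bigr)=r-1,\qquad\text{that is,}\qquad r=\frac{x'}{y'}.
\]
Any two of the three fields meet in $\C$. So if one of $x',y',r$ were constant, all three would be. By \eqref{three} the six points would then lie in $\C P+\C Q$, which was excluded.

We may therefore write
\[
P=c_1\dlog x',\qquad Q=c_2\dlog y',\qquad P-Q=c_3\dlog(x'/y'),
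\]
with $c_1\in N_x$, $c_2\in N_y$ and $c_3\in N_{x/y}$. The forms $\dlog x'$ and $\dlog y'$ are independent over $M$, so $c_1=c_3=c_2\in\C^\times$. Now \eqref{three} gives
\[
P'=c_1\dlog(x'-1),\qquad Q'=c_1\dlog(y'-1),\qquad R=c_1\dlog(x'-y').
\]
All five forms are regular on $V$, so $(x',y')$ is a pentagon on $V$.

It remains to remove $t$. Let $u$ be one of the five units on $U$. For all but finitely many $t$, we have shown that $\delta(u)$ lies in the $\C$-span of $\dlog\cO(V)^\times$. Taking two values of $t$, we find that $\theta'(\alpha^*[u])$ lies in this span. A nonzero element of the span has a nonzero residue on $\overline V$, because $\cO(V)^\times/\C^\times$ injects into the group of divisors on $\overline V$. So $\theta'(\alpha^*[u])=0$, and the form $\delta(u)$ represents $\alpha^*[u]$. This proves the proposition with $c=2\pi i\,c_1$. The scalar lies in $\Ql$ because $\alpha^*[x]$ and $[x']$ are both nonzero $\Ql$-classes.
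\end{proof}

\begin{proposition}[The Two Sums Lemma]\label{sums}
Let $w=a_1+b_1=a_2+b_2$, where $w,a_i,b_i$ are units on $U$ and $a_1/b_1$, $a_2/b_2$ are algebraically independent. Let $c\in\Ql^\times$, and let $a_i',b_i'$ be units on $V$ with
\[
\alpha^*[a_i]=c[a_i'],\qquad\alpha^*[b_i]=c[b_i'],\qquad a_1'+b_1'=a_2'+b_2'=:w'.
\]
Then $w'$ is a unit on $V$, and $\alpha^*[w]=c[w']$.
\end{proposition}

\begin{proof}
The unit $u_i=-a_i/b_i$ is exceptional, with $1-u_i=w/b_i$. Put $u_i'=-a_i'/b_i'$. Since $c[u_i']=\alpha^*[u_i]\neq0$, the function $u'_i$ is a nonconstant element of $N_{u_i}$. In particular, $w'\neq0$. On the open set $V^\circ=\{w'\neq0\}$ we have
\[
\varepsilon:=\alpha^*[w]-c[w']=\alpha^*[1-u_i]-c[1-u_i']\qquad(i=1,2).
\]
So $\theta(\varepsilon)$ and $\theta'(\varepsilon)$ lie in $\Omega_{N_{u_1}}\cap\Omega_{N_{u_2}}$, which is zero by Corollary~\ref{fields}. Thus $\varepsilon=0$. Then $\dlog w'$ is a multiple of $\theta(\alpha^*[w])$, which is regular on $V$. Hence $V^\circ=V$.
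\end{proof}

\section{The Global Theory: Derivable Polynomials}

Let $W$, $B$ and $K_0$ be as in Theorem~\ref{main}. Shrinking $W$ around $B$, we assume that it is affine.

\begin{definition}
A function in $\cO(W_{\Qb})$ is \textbf{admissible} if it vanishes at no point above $B$ and its zero set is irreducible or empty.
\end{definition}

Admissibility is preserved by $G_k$. A property holds for \textbf{almost all} elements of a finite-dimensional $\Q$-vector space if it holds outside the zero set of a nonzero polynomial.

We use Bertini's theorem in the following form \cite[Th\'eor\`eme 6.3]{Jou}. Suppose that $g_1,\dots,g_r\in\cO(W_{\Qb})$ generate a field of transcendence degree $\geq2$. Then $b_0+\sum b_ig_i$ has irreducible zero set for all $b$ in a dense Zariski open subset of $\Qb^{\,r+1}$. In particular, it is admissible for almost all $b\in\Q^{r+1}$.

\begin{lemma}\label{net}
There are algebraically independent $t_1,t_2\in\cO(W_{\Qb})$ such that every nonzero $\Q$-linear combination of $1,t_1,t_2$ is admissible.
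\end{lemma}

\begin{proof}
Take algebraically independent $s_1,s_2\in\cO(W)$. There is a nonzero polynomial $D$, over some number field $k'$, such that $b_0+b_1s_1+b_2s_2$ is admissible whenever $D(b)\neq0$. Put $e=\max(2,\deg D)$. Choose six algebraic numbers $\lambda_{ij}$ in turn, each of degree $>e$ over the field generated by $k'$ and its predecessors. They satisfy no nonzero polynomial of degree $\leq e$ over $k'$.

Set $t_i=\lambda_{i0}+\lambda_{i1}s_1+\lambda_{i2}s_2$ for $i=1,2$. These are independent because $\lambda_{11}\lambda_{22}\neq\lambda_{12}\lambda_{21}$. Let $a_0,a_1,a_2\in\Q$ with $(a_1,a_2)\neq0$. The value of $D$ on the coefficients of $a_0+a_1t_1+a_2t_2$ is a nonzero polynomial of degree $\leq e$ in the $\lambda_{ij}$, so it does not vanish.
\end{proof}

Let $v_1,\dots,v_s$ generate $\cO(W_{\Qb})^\times$ modulo constants. Choose a finite Galois extension $K|k$ which contains $K_0$ and over which $t_1,t_2$ and the $v_j$ are defined. Put $A=\cO(W_K)$. Extend $t_1,t_2$ to generators $t_1,\dots,t_m$ of $A$ \emph{as a $\Q$-algebra}. For $i\geq3$, replace $t_i$ by a sufficiently general $\Q$-linear combination of $1,t_1,t_2,t_i$. By Bertini's theorem we may then assume the following:
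\begin{quote}
each $t_i$ and each $t_i-1$ is admissible; for $i\geq2$, the function $t_i-t_1$ is admissible and $t_i$ is algebraically independent of $t_1$.
\end{quote}
Let $\pi:\Q[T_1,\dots,T_m]\to A$ be the surjection with $\pi(T_i)=t_i$.

\begin{definition}
The set $\cD$ of \textbf{derivable} polynomials is the smallest subset of $\Q[T_1,\dots,T_m]$ with the following properties.
\begin{enumerate}
\item[(D1)] It contains $\Q^\times$, all $T_i$ and $T_i-1$, and all $T_i-T_1$ with $i\geq2$.
\item[(D2)] It is closed under products.
\item[(D3)] Suppose that $p=a_1+b_1=a_2+b_2$ with $a_i,b_i\in\cD$, that $\pi(a_1)/\pi(b_1)$ and $\pi(a_2)/\pi(b_2)$ are algebraically independent, and that $\pi(p)$ is admissible. Then $p\in\cD$.
\end{enumerate}
\end{definition}

The image under $\pi$ of a derivable polynomial is a product of admissible functions.

\begin{theorem}[The Derivation Theorem]\label{derive}
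Every polynomial $p$ for which $\pi(p)$ is admissible is derivable.
\end{theorem}

\begin{proof}
\emph{Step 1: every nonzero linear combination of $1,T_1,T_2$ is derivable.}
View these as the equations of the lines in $\mathbb P^2(\Q)$, with $1$ defining the line at infinity. Call a point \emph{known} if it lies on two derivable lines. Linear pencils with different centers give algebraically independent functions. So by (D3) and Lemma~\ref{net}, the line through two known points is derivable. In particular, we may draw the parallel to a derivable line through a known point.

We start with the lines $T_i=0$, $T_i=1$ and $T_1=T_2$. The parallels to the diagonal through $(j,0)$ and $(j,1)$ produce the points $(j+1,1)$ and $(j-1,0)$. This yields all lines $T_1=j$ with $j\in\Z$. Intersecting with the diagonal yields the lines $T_2=j$, so all integral points are known. The line through $(0,0)$ and $(j,j')$, with $j\neq0$, meets $T_1=1$ at height $j'/j$. This yields all rational horizontal lines, and then all rational vertical lines. So every rational affine point is known, and Step 1 follows.

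The remaining steps use one observation. Let $F$ be a finite-dimensional space of polynomials containing $1,T_1,T_2$, and let $g,u\in\Qb(W)$ with $g\neq0$. Then
\begin{equation}\label{proper}
\{a\in F:\ \pi(a)/g\text{ is algebraic over }\Qb(u)\}\ \text{ is a proper subspace of }F,
\end{equation}
since otherwise $t_1$ and $t_2$ would both be algebraic over $\Qb(u)$.

\emph{Step 2: for each $d\geq1$, almost all polynomials of degree $\leq d$ are derivable.}
List the monomials in order of degree, beginning with $1,T_1,T_2$. Suppose that almost all elements of the span $F$ of an initial segment are derivable; Step 1 starts the induction. Write the next monomial as $T_i\mu$, with $\mu\in F$ a monomial. An element of $F\oplus\Q T_i\mu$ has the two expressions
\[
p=a+\lambda T_i\mu=(a+\lambda\mu)+\lambda(T_i-1)\mu\qquad(a\in F,\ \lambda\in\Q).
\]
For almost all $(a,\lambda)$, the four summands are derivable and $\pi(p)$ is admissible. The field generated by the two ratios in (D3) contains $\pi(p)/(t_i\pi(\mu))$ and $\pi(p)/((t_i-1)\pi(\mu))$. It therefore contains $t_i$ and $\pi(p)/\pi(\mu)$. By \eqref{proper}, these are algebraically independent for almost all $p$. So (D3) applies.

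\emph{Step 3.} Let $\pi(p)$ be admissible, and take $d\geq\max(1,\deg p)$. By Step 2, both $a$ and $p-a$ are derivable for almost all $a$ of degree $\leq d$. Applying \eqref{proper} twice, choose two such polynomials $a_1,a_2$ with $\pi(a_1)/\pi(p)$ and $\pi(a_2)/\pi(p)$ algebraically independent. Then (D3) applies to $p=a_i+(p-a_i)$.
\end{proof}

\section{The Proof of the Anabelian Neighborhood Theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
We keep the notation of the previous section. By Theorem~\ref{derive}, the following finitely many polynomials are derivable:
\begin{enumerate}
\item[(a)] $T_1+g$ and $T_1+g-1$, where $g$ runs through a finite set of generators of $\ker\pi$;
\item[(b)] a preimage under $\pi$ of each $v_j$;
\item[(c)] $p_{\tau,i}$ and $p_{\tau,i}-1$, where $\tau\in\Gal(K|k)$ and $p_{\tau,i}$ is a preimage of $\tau t_i$.
\end{enumerate}
Let $\cA\subset\cD$ be a finite set containing these, the nonconstant polynomials in (D1), and every polynomial used in chosen derivations of them. Put
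\[
h=\prod_{\tau\in\Gal(K|k)}\ \prod_{p\in\cA}\tau\pi(p)\in\cO(W),\qquad U=\{h\neq0\}\subseteq W.
\]
Then $U$ is affine and contains $B$, and $\cO(U_K)=A[1/h]$.

\emph{Proof of (A1).} Let $R\subseteq\cO(U_K)$ be the $\Q$-algebra generated by the exceptional units. It is stable under $\Gal(K|k)$. It contains the $t_i$, and hence $A$. It also contains $1/\pi(p)$ for each $p\in\cA$, by induction along the derivations. Indeed, $1/t_i$, $1/(1-t_i)$ and $t_i/(t_i-t_1)$ are exceptional, and so is $\pi(a_1)/\pi(p)$ in (D3). So $R=A[1/h]$.

Each irreducible component of $W_\C\setminus U_\C$ is the whole zero set of some $\tau\pi(p)$ with $p\in\cA$. Consequently,
\begin{equation}\label{units}
\text{the $v_j$ and the $\tau\pi(p)$, $p\in\cA$, generate a subgroup of finite index in }\cO(U_\C)^\times/\C^\times.
\end{equation}
This proves (A1).

\emph{Proof of (A2).} Uniqueness follows from (A1) and Lemma~\ref{unique}. For existence, let $\alpha:\pl(V)\to\pl(U)$ be nondegenerate. Apply Proposition~\ref{pentagon} to the pentagons $(t_i,t_1)$ for $i\geq2$. By Lemma~\ref{unique}, they all yield the same scalar $c$ and the same function $t_1'$. We obtain functions $t_1',\dots,t_m'$ on $V$, and so a ring homomorphism
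\[
\tilde\rho:\Q[T_1,\dots,T_m]\to\cO(V),\qquad T_i\mapsto t_i'.
\]
We claim that, for each $p\in\cA$,
\begin{equation}\label{correct}
\tilde\rho(p)\text{ is a unit on }V\quad\text{and}\quad\alpha^*[\pi(p)]=c[\tilde\rho(p)].
\end{equation}
For the polynomials in (D1), this is Proposition~\ref{pentagon}. The property is clearly preserved by (D2), and it is preserved by (D3) by Proposition~\ref{sums}. The claim follows.

Apply \eqref{correct} to the polynomials in (a). Their images under $\pi$ are $t_1$ and $t_1-1$, so Lemma~\ref{unique} gives $\tilde\rho(T_1+g)=t_1'$. Hence $\tilde\rho$ kills $\ker\pi$. It therefore induces a homomorphism $\rho:A\to\cO(V)$.

For $\tau\in\Gal(K|k)$, the same argument applies with $\tau\pi$ in place of $\pi$. It gives a scalar $c_\tau$ and a homomorphism $\rho_\tau:A\to\cO(V)$ such that each $\rho_\tau(\tau\pi(p))$, $p\in\cA$, is a unit with $\alpha^*[\tau\pi(p)]=c_\tau[\rho_\tau(\tau\pi(p))]$. By (c), the classes $\alpha^*[\tau t_i]$ and $\alpha^*[\tau t_i-1]$ are computed both by $(\rho,c)$ and by $(\rho_\tau,c_\tau)$. Lemma~\ref{unique} gives $c_\tau=c$ and $\rho_\tau(\tau t_i)=\rho(\tau t_i)$. The $\tau t_i$ generate $A$, so $\rho_\tau=\rho$.

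It follows that $\rho(h)$ is a unit, so $\rho$ defines a morphism $f:V\to U_K$. The identity $\alpha^*[u]=c[f^*u]$ holds for the generators in \eqref{units}. It also holds for $u\in K^\times$, since $f^*u$ is then constant. So it holds for all $u\in\cO(U_K)^\times$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{isom}]
By (A1), the units of $U'_{K'}$ generate a subgroup of finite index in the torsion-free group $\cO(U'_\C)^\times/\C^\times$. So every $\gamma\in\Aut(\C|K')$ acts trivially on this group. Then $\gamma\circ f^*$ satisfies the same identity in (A2) as $f^*$, and therefore equals $f^*$. Hence $f^*$ takes values in $\cO(U'_{K'})$, and $f$ descends to a morphism $U'_{K'}\to U_K$.

In the same way, $\alpha^{-1}$ gives a morphism $U_K\to U'_{K'}$. Both composites satisfy (A2) for the identity homomorphism, so by uniqueness they are identity maps. Extending the resulting isomorphism $K\to K'$ to $\Qb$ gives $U'_{\Qb}\simeq U_{\Qb}$. The converse is the functoriality of the \'etale fundamental group.
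\end{proof}

\section{Application: Finite Covers and Galois Groups of Number Fields}

\begin{proof}[Proof of Theorem~\ref{approx}]
We may assume that $W$ is affine. The connected $\Gamma$-torsor defined by $\psi$ descends to a $\Gamma$-torsor $W'\to W_{k_1}$ over a number field $k_1\supseteq k$. Choose a finite $\Gamma$-stable set $E$ of nonconstant generators of the $\Q$-algebra $\cO(W')$ which includes generators of $\cO(W_{k_1})$. After adding one large integer to all of them, we may assume that none takes the value $0$ or $1$ above $B$.

By Theorem~\ref{main}, there is an anabelian open subset $U'\subseteq W'$ which contains the preimage of $B$ and on which all elements of $E$ are exceptional units. By Theorem~\ref{main} again, there is an anabelian $U\subseteq W$, containing $B$ and with $K\supseteq K_0k_1$, whose preimage $U''\subseteq W'$ lies in $U'$.

Let $\alpha:\pe(V)\to\pe(U)$ be an isomorphism, and let $V'\to V$ be the connected $\Gamma$-torsor defined by $\psi\circ\alpha$. Then $\alpha$ restricts to an isomorphism $\alpha':\pe(V')\to\pe(U'')$, whose action on $H^1$ commutes with $\Gamma$. By Lemma~\ref{nondeg}, the composite $\pl(V')\to\pl(U'')\to\pl(U')$ is nondegenerate. So (A2) for $U'$ gives a morphism $f':V'\to W'$ and a scalar $c'$ with
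\[
\alpha'^*[e]=c'[f'^*e],\qquad\alpha'^*[1-e]=c'[1-f'^*e]\qquad(e\in E).
\]
For $\gamma\in\Gamma$ we obtain
\[
c'[\gamma^*f'^*e]=\alpha'^*[\gamma^*e]=c'[f'^*\gamma^*e],
\]
and likewise with $1-e$ in place of $e$. By Lemma~\ref{unique}, $\gamma^*f'^*e=f'^*\gamma^*e$. So $f'$ is $\Gamma$-equivariant.

For $e\in E\cap\cO(W_{k_1})$, the same lemma shows that $f'^*e$ is the pullback of $f^*e$ to $V'$. So $f'$ covers the composite $V\to U_K\to W_{k_1}$. Therefore $V'$ is the pullback of the torsor $W'$ along this composite, which is the assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{galois}]
Every automorphism of $U_K$ lifts to $U_{\Qb}$, and so comes from $G_k$. Thus $\Aut(U_K)=\Gal(K|k)$. By Corollary~\ref{isom} and the uniqueness in (A2), the assignment $\alpha\mapsto f$ is a homomorphism $\Out(\pe(U))\to\Aut(U_K)$. Kummer classes are Galois-equivariant up to the cyclotomic character, so this homomorphism sends $g_*$ to the automorphism of $U_K$ induced by $g\in G_k$. For the last claim, take $V=U_\C$ in Theorem~\ref{approx} and lift $f$ to an element of $G_k$.
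\end{proof}

\section{Application: Strong Rigidity and Belyi's Theorem}

Write $F_2=\pt(\cM_{0,4})$, where $\cM_{0,4}=\mathbb P^1\setminus\{0,1,\infty\}$. We need two classical facts.

First, by Nielsen's theorem $\Out(F_2)=\mathrm{GL}_2(\Z)$. So an automorphism of $F_2$ which acts by a scalar on $H_1$ is, up to an inner automorphism, either the identity or the automorphism induced by complex conjugation.

Second, $\pt(\cM_{0,5})$ is the pure mapping class group of the sphere with five punctures. An element with a pseudo-Anosov component has abelian centralizer, and so does a product of nontrivial powers of two commuting Dehn twists about distinct curves. By the Nielsen--Thurston classification \cite{Iva}, an element with nonabelian centralizer is therefore a power of a Dehn twist. Dehn twists are meridians of boundary divisors, so they are nonzero in $H_1(\cM_{0,5},\Q)$. Consequently,
\begin{equation}\label{NT}
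\text{an element of $\pt(\cM_{0,5})$ with nonabelian centralizer and zero class in $H_1(\cM_{0,5},\Q)$ is trivial.}
\end{equation}

\begin{lemma}\label{nielsen}
Let $U$ be anabelian over $k$. Let $(x,y)$ be a pentagon on $U$, defined over $k$, such that the general geometric fiber of $x$ is irreducible. Let $\alpha:\pt(V)\to\pt(U)$ be an isomorphism, and put $x'=f^*x$. Then $x'_*:\pt(V)\to F_2$ is surjective, and $x_*\circ\alpha=\nu\circ x'_*$ for an automorphism $\nu$ of $F_2$ which acts by a scalar on $H_1$.
\end{lemma}

\begin{proof}
Put $y'=f^*y$. By Proposition~\ref{pentagon} and Lemma~\ref{unique}, $(x',y')$ is a pentagon on $V$. The homomorphism $\eta=(x,y)_*\circ\alpha$ acts on rational homology as $c$ times $(x',y')_*$.

\emph{Step 1: the general fiber of $x'$ is connected.}
The curves $C_0=x(U_\C)$ and $x(U_\sigma)$ are open in $\cM_{0,4}$ and have the same number of punctures. Factor $x'$ as a pencil $g:V\to C$ followed by a dominant map $C\to x(U_\sigma)$ of some degree $d$. The Riemann--Hurwitz formula gives
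\[
b_1(C)-1\geq d\,(b_1(C_0)-1).
\]
By Proposition~\ref{pencil} applied to $\alpha^{-1}$, the space $(\alpha^{-1})^*g^*H^1(C,\Ql)$ comes from a pencil on $U_\C$. This space contains $[x]$, so the pencil is $x:U_\C\to C_0$. Hence $b_1(C)\leq b_1(C_0)$, and $d=1$. In particular, $x'_*$ is surjective.

\emph{Step 2: factorization over a smaller curve.}
Choose a finite set $S\subset\cM_{0,4}$ such that $V^\circ=x'^{-1}(\cM_{0,4}\setminus S)$ is a fiber bundle over $\cM_{0,4}\setminus S$. The map $x_*\circ\alpha:\pt(V^\circ)\to F_2$ is surjective. The image of the fundamental group of a fiber is a finitely generated normal subgroup of $F_2$. It lies in the commutator subgroup, so it has infinite index and is therefore trivial. Thus $x_*\circ\alpha=\nu^\circ\circ x'_*$ on $\pt(V^\circ)$, for some $\nu^\circ:\pt(\cM_{0,4}\setminus S)\to F_2$.

\emph{Step 3: $\nu^\circ$ kills the loop around each $s\in S$.}
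The map $(x',y')$ is dominant. So some smooth compactification of $V^\circ$ has a boundary divisor $D$ which dominates the curve $\{x=s\}\subset\cM_{0,5}$. Shrink $D$ so that it is smooth, meets no other boundary divisor, and maps into $\cM_{0,5}$. Let $H$ be the fundamental group of a punctured tubular neighborhood of $D$, and let $\gamma\in H$ be the meridian, which is central.

Since $(x',y')$ extends across $D$, the class of $\eta(\gamma)$ in $H_1(\cM_{0,5},\Q)$ is zero. Since $y'$ is nonconstant on $D$, the subgroup $y_*\alpha(H)\subseteq F_2$ spans $H_1(F_2,\Q)$, and so is nonabelian. Hence $\eta(\gamma)$ has nonabelian centralizer, and $\eta(\gamma)=1$ by \eqref{NT}. Now $x'_*\gamma$ is a nonzero power of the loop around $s$, and $F_2$ is torsion-free. So $\nu^\circ$ kills that loop.

Therefore $\nu^\circ$ descends to a surjection $\nu:F_2\to F_2$. It is an automorphism because $F_2$ is Hopfian, and it acts on $H_1$ by $c$.
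\end{proof}

The last ingredient is due to Gabber and Loeser \cite{GL}; see \cite{LMW} for complex coefficients.

\begin{theorem}[Gabber--Loeser]\label{GL}
Let $\cP$ be a perverse sheaf on $T=(\C^\times)^N$.
\begin{enumerate}
\item For all rank one local systems $L$ in a dense Zariski open set of characters, $H^j_c(T,\cP\otimes L)$ vanishes for $j\neq0$ and has dimension $\chi(T,\cP)$ for $j=0$.
\item If $\cP$ is simple and $\chi(T,\cP)=0$, then its support is stable under a subtorus of positive dimension.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{rigid}]
By Bertini's theorem, we may shrink $W$ around $B$ so that it carries a pentagon $(x,y)$ as in Lemma~\ref{nielsen}; take for $x$ the ratio of two general members of a very ample linear system. Write $k=\Q(j)$. By Belyi's theorem \cite{Bel}, the elliptic curve with invariant $j$ has an open subset $Y$ which is a finite \'etale cover of $\cM_{0,4}$ over $\Qb$. Let $\pe(\cM_{0,4})\to\Gamma$ define its Galois closure. Let $\psi$ be the composite of this map with the surjection $x_*:\pe(W)\to\pe(\cM_{0,4})$, and choose $U$ as in Theorem~\ref{approx}.

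\emph{Part 1.} Extend $\sigma$ to $\Qb$. By Theorem~\ref{approx}, the pullback of the cover $Y$ along $x_*\circ\alpha$ is isomorphic to $x'^*(Y^\sigma)$. By Lemma~\ref{nielsen} and Nielsen's theorem, it is also isomorphic to $x'^*Y$ or to $x'^*\overline Y$, where $\overline Y$ is the complex conjugate cover. Since $x'_*$ is surjective, $Y^\sigma$ is isomorphic to $Y$ or to $\overline Y$. So $\sigma(j)$ equals $j$ or $\bar\jmath$, and $U_\sigma$ is $U_\C$ or its complex conjugate.

\emph{Part 2.} The schemes $U^\tau_{\Qb}$ and $U_{\Qb}$ are isomorphic, and their Kummer classes correspond up to a scalar. So $U^\tau$ is anabelian. If $\pt(U^\tau)\simeq\pt(U)$, then Corollary~\ref{isom} shows that $f:U^\tau_\C\to U_\sigma$ is an isomorphism, and Part 1 applies. The converse is clear.

\emph{Part 3.} Let $\dim V=\dim U=n$, and let $\alpha$ be induced by a homotopy equivalence $q:V(\C)\to U(\C)$. By Part 1, it suffices to show that $f:V\to U_\sigma$ is an isomorphism.

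Let $u_1,\dots,u_N$ be exceptional units which generate $\cO(U_K)$. They embed both $U_\C$ and $U_\sigma$ as closed subvarieties of $T=(\C^\times)^N$. On $H^1(T,\C)$ we have $q^*=cf^*$. Some $n$ of the $u_i$ are algebraically independent. The product of their classes is nonzero in $H^n(U,\C)$, so the product of the corresponding classes $[f^*u_i]$ is nonzero. Hence $f$ is dominant.

No $u_i$ takes the value $1$ on $U_\sigma$, so $U_\sigma$ contains no translate of a subtorus of positive dimension. By Theorem~\ref{GL}, every nonzero perverse sheaf on $U_\sigma$ therefore has positive Euler characteristic.

Put $\cP=Rf_!\C_V[n]$. For $\lambda\in H^1(T,\C)$, let $L_\lambda$ be the local system with monodromy $\exp\lambda$. Then $f^*L_\lambda\simeq q^*L_{\lambda/c}$. Poincar\'e duality on $V$ and on $U$, together with the homotopy equivalence $q$, gives
\[
\dim H^i_c(U_\sigma,\cP\otimes L_\lambda)=\dim H_c^{n+i}(V,f^*L_\lambda)=\dim H_c^{n+i}(U,L_{\lambda/c}).
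\]
Take $\lambda$ general. By Theorem~\ref{GL}, the left side equals $\chi({}^p\mathcal H^i\cP)$. The right side is $0$ for $i\neq0$, and is $(-1)^n\chi(U)=(-1)^n\chi(U_\sigma)$ for $i=0$. So $\cP$ is perverse, and it has the same Euler characteristic as the simple perverse sheaf $\C_{U_\sigma}[n]$.

The trace map $\cP\to\C_{U_\sigma}[n]$ is nonzero because $f$ is dominant. It is therefore surjective, and its kernel has Euler characteristic zero. So it is an isomorphism. Taking stalks, every fiber of $f$ has compactly supported cohomology $\C$, concentrated in degree $0$, and so is a single point. A bijective morphism of smooth complex varieties is an isomorphism.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{belyi}]
A function field defined over $\Qb$ has a model over a number field, and Theorem~\ref{rigid} applies.

Conversely, let $Y$ be a strongly rigid model. Spread out $Y$, with a normal crossing compactification, over a variety $S$ defined over $\Qb$. After shrinking $S$, the family is topologically locally trivial over the connected space $S(\C)$. The fiber over a point of $S(\Qb)$ is then homeomorphic to $Y$, so it is isomorphic to $Y$ or to its complex conjugate. In either case $Y$ is defined over $\Qb$.
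\end{proof}

\section{Acknowledgements}

The aim of reconstructing a model rather than a function field, and the question about finitely presented groups, come from \cite{Sil}. Recovering a function as the ratio of two proportional $1$-forms goes back to Castelnuovo and de Franchis. Reading addition as collinearity is central to the work of Bogomolov--Tschinkel \cite{BT} and Pop \cite{Pop}; see also \cite{PT}. Section 4 is a variant of the constructions of von Staudt and Mn\"ev \cite{Mne}, and Paranjape \cite{Par} earlier used rigid configurations to characterize varieties over $\Qb$. The use of Belyi maps to distinguish fundamental groups of conjugate varieties follows \cite{BCG,GJ}.

\end{document}
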